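\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\Cc}{\mathcal C_c}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\ba}{\mathbf a}
\newcommand{\bd}{\mathbf d}
\newcommand{\uu}{\mathfrak u^\vee}
\newcommand{\hh}{\mathfrak h}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}
\title[Exact denominators of intertwining operators]{Exact denominators of normalized intertwining operators and the Braverman--Kazhdan Schwartz space}
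\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a quasi-split reductive group with simply connected derived group over a non-archimedean local field (split, if the characteristic is positive). Let $P,Q$ be parabolic subgroups with a common Levi factor $M$. For split $G$, Braverman and Kazhdan defined a unitary operator $\cF_{P,Q}:L^2(G/[P,P])\to L^2(G/[Q,Q])$ by a formula valid on an inexplicit dense subspace.

We define $\cF_{P,Q}$ for quasi-split $G$ and find its exact denominator. It is the inverse of the $L$-factor attached to the kernel of a principal nilpotent of $\mathfrak m^\vee$. This gives a formula for $\cF_{P,Q}$ on all test functions. The proof is uniform in $G$, $P$ and $Q$.

As applications we characterize the Schwartz space $\cS(G,M)$, prove the bounded support conjecture of Braverman and Kazhdan, and show that $\cS(G,M)$ is local on the affine closure of $G/[P,P]$.
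\end{abstract}
\maketitle

\section{Introduction}

\subsection{Notation}
Let $F$ be a non-archimedean local field with residue field of order $q$, and let $\psi$ be a non-trivial additive character of $F$. We write $W_F$ for the Weil group. Uniformizers correspond to geometric Frobenius elements. Boldface letters denote varieties over $F$, and ordinary letters their $F$-points.

Let $\mathbf G$ be a connected quasi-split reductive group with simply connected derived group. If $\operatorname{char}F>0$ we assume that $\mathbf G$ is split. This is done only to stay within the hypotheses of the results quoted in Section~\ref{known}. Let $\mathbf T$ be the centralizer of a maximal split torus and $W$ the relative Weyl group. Parabolic and Levi subgroups are defined over $F$ and contain $\mathbf T$.

For a Levi subgroup $\mathbf M$ put $\mathbf M^\ab=\mathbf M/[\mathbf M,\mathbf M]$, and let $\cP(M)$ be the set of parabolic subgroups with Levi factor $M$. For $P\in\cP(M)$ let $U_P$ be the unipotent radical and $\bar P$ the opposite parabolic. Put $\delta_P(m)=|\det\Ad(m)|_{\operatorname{Lie}U_P}|$ and $\mathbf X_P=\mathbf G/[\mathbf P,\mathbf P]$. Since $\mathbf T\cap[\mathbf M,\mathbf M]$ is an induced torus, $T\to M^\ab$ is onto and $G$ is transitive on $X_P$. The group $M^\ab$ acts on functions on $X_P$ by
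\[
(mf)(x)=\delta_P(m)^{1/2}f(xm).
\]
A function on $X_P$ is \emph{smooth} if an open subgroup of $G$ fixes it. The smooth functions with compact support form the space $\Cc(X_P)$.

Let $\widehat M^\ab$ be the complex variety of all characters of $M^\ab$, and $\cZ$ its ring of regular functions. The components of $\widehat M^\ab$ are indexed by the characters $\sigma$ of the maximal compact subgroup of $M^\ab$. On the component of $\sigma$, an element $b\in\cZ$ is a finite sum $b(\chi)=\sum b_m\chi(m)$. We let $b$ act on $\sigma$-isotypic functions by $\sum b_mm$. Thus $\cZ$ acts on all smooth functions on $X_P$.

\subsection{Some results from \cite{BK02}}
For $P,Q\in\cP(M)$ and $f\in\Cc(X_P)$ put
\[
\cR_{P,Q}f(g)=\int_{U_Q\cap U_{\bar P}}f(gu)\,du .
\]
This is a smooth function on $X_Q$. For split $\mathbf G$, Braverman and Kazhdan use a principal nilpotent of $\mathfrak m^\vee$ to define a distribution $\eta_{P,Q,\psi}$ on $M^\ab$. They prove that $\eta_{P,Q,\psi}\circ\cR_{P,Q}$, defined on some dense subspace $\Cc^0(X_P)$, extends to a unitary operator $\cF_{P,Q}$, and that these operators are transitive \cite[Theorems 1.4 and 1.6]{BK02}.

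Their theorems do not describe $\cF_{P,Q}f$ for a general $f\in\Cc(X_P)$, although such functions span their Schwartz space. Even the boundedness of its support is left as a conjecture \cite[Conjecture 5.6]{BK02}. Our purpose is to supply this description.

\subsection{Generalization to the quasi-split case}
Fix $P_0\in\cP(M)$ and a Borel subgroup $B_0\subset P_0$, and use $B_0$ to define ${}^LG=G^\vee\rtimes W_F$. Put $B_M=B_0\cap M$. Let $e\in\mathfrak m^\vee$ be the sum of the simple root vectors of $\mathfrak m^\vee$ in the pinning, and let $h=2\rho_M\in\mathfrak t^\vee$. Then $e,h$ belong to a principal $sl_2$-triple of $\mathfrak m^\vee$ fixed by $W_F$.

Let $\uu_P$ be the nilpotent radical of the parabolic subalgebra dual to $P$, and put $\uu_{P,Q}=\uu_P\cap\uu_{\bar Q}$. For $j\in\frac12\mathbb Z_{\ge0}$ let
\[
E_j=\{x\in\uu_{P,Q}:\ [e,x]=0,\ [h,x]=2jx\}.
\]
This is a representation of ${}^LM^\ab=Z(M^\vee)\rtimes W_F$. A character $\chi$ of a torus has a Langlands parameter $\phi_\chi$. For a representation $E$ of the $L$-group of the torus, let $L(t,\chi,E)$, $\epsilon(t,\chi,E,\psi)$ and $\gamma(t,\chi,E,\psi)$ be the local factors of $E\circ\phi_\chi$ \cite{Ta}. Define
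\begin{equation}\label{ad}
\ba_{P,Q}(\chi)=\prod_jL(-j,\chi,E_j^*)^{-1},\qquad
\bd_{P,Q}(\chi)=\prod_jL(1+j,\chi,E_j)^{-1}.
\end{equation}
With $E_j^+=E_j\cap\uu_{P_0}$ and $E_j^-=E_j\cap\uu_{\bar P_0}$, put
\[
\varepsilon_{P,Q}(\chi)=\prod_j\epsilon(-j,\chi,(E_j^+)^*,\psi)\,\epsilon(-j,\chi,(E_j^-)^*,\bar\psi).
\]
These three functions lie in $\cZ$, and $\varepsilon_{P,Q}$ is a unit. Set $\gamma_{P,Q}=\varepsilon_{P,Q}\ba_{P,Q}/\bd_{P,Q}$.

The Mellin transform along $M^\ab$ turns $\cR_{P,Q}$ into the standard intertwining operator $J_{P,Q}(\chi)$ between degenerate principal series. Measures are normalized in Sections~\ref{mellin} and~\ref{known}.

\begin{Thm}\label{existence}
The operators $\gamma_{P,Q}(\chi)J_{P,Q}(\chi)$ define a unitary isomorphism $\cF_{P,Q}:L^2(X_P)\to L^2(X_Q)$ of $G\times M^\ab$-modules. For all $P,Q,R\in\cP(M)$ we have $\cF_{P,P}=\id$ and $\cF_{Q,R}\circ\cF_{P,Q}=\cF_{P,R}$.
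\end{Thm}

For split $\mathbf G$, the Mellin transform of $\eta_{P,Q,\psi}$ is $\prod_j\gamma(-j,\chi,E_j^*,\psi)$. So we recover the operators of \cite{BK02}, except that the use of $\bar\psi$ on $E_j^-$ introduces a sign on each component of $\widehat M^\ab$. This sign makes transitivity exact. It compensates for the $-1$ in the Fourier inversion formula.

\subsection{$\cF_{P,Q}$ on all test functions}
Our main result is the following.

\begin{Thm}\label{formula}
Let $P,Q\in\cP(M)$ and $b\in\cZ$.
\begin{enumerate}
\item $b\,\cR_{P,Q}(\Cc(X_P))\subset\Cc(X_Q)$ if and only if $b\in\ba_{P,Q}\cZ$.
\item $b\,\cF_{P,Q}(\Cc(X_P))\subset\Cc(X_Q)$ if and only if $b\in\bd_{P,Q}\cZ$.
\item For every $f\in\Cc(X_P)$ we have
\[
\cF_{P,Q}f=\bd_{P,Q}^{-1}\bigl(\varepsilon_{P,Q}\,\cR_{P,Q}(\ba_{P,Q}f)\bigr).
\]
The function in parentheses lies in $\Cc(X_Q)$, and $\bd_{P,Q}^{-1}$ acts on it through its expansion in geometric series. The resulting sum is locally finite on $X_Q$ and converges in $L^2(X_Q)$.
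\end{enumerate}
\end{Thm}

In particular, one can take $\Cc^0(X_P)=\ba_{P,Q}\Cc(X_P)$ in \cite[Theorem 1.6]{BK02}.

\subsection{Examples}
Let $G=SL(n)$, let $P$ be the stabilizer of a line, and let $Q=\bar P$. Then $\cF_{P,Q}$ is the Fourier transform on $F^n$. Only $j=(n-2)/2$ occurs, and $\bd_{P,Q}f(y)=f(y)-f^\natural(\varpi^{-1}y)$. Here $\varpi$ is a uniformizer and $f^\natural$ is the average of $f$ over the units. So $\bd_{P,Q}$ removes the constant germ at the origin.

Now let $G$ be of type $E_8$, let $M$ be of type $E_7$, and let $Q=\bar P$. The space $\uu_P$ is a sum of $sl_2$-modules of dimensions $28,18,10,1$. Identify $M^\ab$ with $F^\times$ by the simple coroot outside $M$. Then the poles of $J_{P,Q}(\chi)$, with multiplicities, are those of
\[
L(-\tfrac{27}2,\chi^{-1})\,L(-\tfrac{17}2,\chi^{-1})\,L(-\tfrac92,\chi^{-1})\,L(0,\chi^{-2}).
\]
Factoring $J_{P,Q}$ into rank one operators only bounds them by a product of $57$ such factors.

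\subsection{The space $\cS(G,M)$}
As in \cite{BK02}, use the operators $\cF_{P,Q}$ to identify all the spaces $L^2(X_P)$ with one space $L^2(G,M)$, and put $\cS(G,M)=\sum_P\Cc(X_P)$. We write $f_P$ for the function on $X_P$ defined by $f\in L^2(G,M)$, and $\cS(X_P)=\{f_P:f\in\cS(G,M)\}$.

Put $\bd_P=\bd_{\bar P,P}$, and let $\overline X_P$ be the set of $F$-points of $\operatorname{Spec}F[\mathbf X_P]$. Let $M_P^+\subset M^\ab$ be the set of elements whose valuation lies in the cone spanned by the images of the coroots of $U_P$.

\begin{Thm}\label{schwartz}
\begin{enumerate}
\item A smooth vector $f\in L^2(G,M)$ lies in $\cS(G,M)$ if and only if $\bd_Pf_P\in\Cc(X_P)$ for every $P\in\cP(M)$.
\item The support of every $f\in\cS(X_P)$ lies in $\Omega M_P^+$ for some compact $\Omega\subset X_P$. It is relatively compact in $\overline X_P$.
\item $\cS(X_P)$ is stable under multiplication by locally constant functions on $\overline X_P$.
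\end{enumerate}
\end{Thm}

For split semisimple $\mathbf G$, part (2) is \cite[Conjecture 5.6]{BK02}. If the center is not compact, that conjecture must be read with finitely many translates of the cone, even for $f\in\Cc(X_P)$. Part (2) proves it in that form.

\subsection{Relation to earlier work}
For $M=T$ the operators are due to Gelfand and Graev in the split case, and to Gurevich and Kazhdan \cite{GK} in the quasi-split case. For split $G$ and $M=T$, bounded support is proved in \cite{BK99}. Theorem~\ref{existence} is a short deduction from the work of Keys and Shahidi \cite{KS}, using the $sl_2$-cancellation of \cite{BK02}. The substance of this paper lies in Theorems~\ref{formula} and~\ref{schwartz}.

For Siegel parabolics, the poles of $J_{P,\bar P}$ were found by Piatetski-Shapiro and Rallis \cite{PSR} and by Kudla and Sweet \cite{KuS}; see also \cite{Ik}. For maximal parabolics of split simple groups, Getz, Hsu and Leslie \cite{GHL} define a Schwartz space by conditions on the poles of Mellin transforms, and give a formula for $\cF_{P,\bar P}$ on it.

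The closest results are those of Hsu \cite{Hsu}. For maximal parabolics of split classical groups and of $G_2$, he bounds the poles case by case. He deduces that the space of \cite{GHL} contains $\Cc(X_P)$, equals $\cS(X_P)$, and is local. Types $E$ and $F$ are left open there. We treat all types, all parabolics and quasi-split groups by one argument. Unlike \cite{GHL,Hsu}, we do not treat archimedean fields.

The analogue of Theorem~\ref{formula}(1) for generic tempered inducing data is the subject of a conjecture of Casselman and Shahidi \cite{CSh}; see \cite{Luo} for classical groups. Reeder \cite{Re} applied equivariant $K$-theory to intertwining operators for Iwahori-spherical representations, and the unramified split case of our bound may also be accessible by his methods.

Our proof borrows two further ideas. The conditions (a) and (b) in Section~\ref{pair} are a local form of the description of Hecke algebras by Ginzburg, Kapranov and Vasserot \cite{GKV}. The principle that the support of an equivariant sheaf forces its class to be divisible is standard \cite{CG,GrK}. It has been used to explain wheel conditions in Hall algebras; see \cite{Gu} and the references there.

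\subsection{Contents}
Section~\ref{Storus} collects properties of the factors \eqref{ad} and of the Mellin transform. In Section~\ref{Sborel} we show that the long intertwining integral of the principal series belongs to a family of functions which satisfy certain congruences. In Section~\ref{Sdiv} we prove that these congruences force the vanishing which cancels the unwanted poles. Theorems~\ref{existence} and~\ref{formula} are proved in Section~\ref{Sproof}, and Theorem~\ref{schwartz} in Section~\ref{Sspace}.

\section{The factors $\ba_{P,Q}$ and $\bd_{P,Q}$}\label{Storus}

\subsection{Unramified twists}
Let $Z$ be the identity component of $Z(M^\vee)^{W_F}$. Its centralizer in $G^\vee$ is $M^\vee$, and its weights on $\uu_P$ lie in an open half-space.

An element $z\in Z$ defines the unramified character of $M^\ab$ whose parameter sends Frobenius to $z$. This character is $m\mapsto z^{v(m)}$, where $v:M^\ab\to X^*(Z)$ is the valuation. The kernel of $v$ is the maximal compact subgroup. For every $\chi_0$, the map $z\mapsto\chi_0z$ is a finite \'etale covering of a component of $\widehat M^\ab$.

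If $\chi_0$ is unitary, all Frobenius eigenvalues of $E_j\circ\phi_{\chi_0}$ have absolute value $1$. Hence
\begin{equation}\label{factors}
\bd_{P,Q}(\chi_0z)=\prod_k(1-c_kz^{\lambda_k}),\qquad
\ba_{P,Q}(\chi_0z)=\prod_k(1-c'_kz^{-\lambda_k}),
\end{equation}
where the $\lambda_k$ are weights of $Z$ on $\uu_{P,Q}$ and $|c_k|<1\le|c'_k|$.

We say that $Q$ is \emph{between} $P$ and $R$ if $\uu_{P,R}=\uu_{P,Q}\oplus\uu_{Q,R}$. Then $\ba_{P,R}=\ba_{P,Q}\ba_{Q,R}$, and likewise for $\bd$, $\varepsilon$ and $\gamma$. Every $Q\in\cP(M)$ is between $P$ and $\bar P$.

\begin{Lem}\label{torus}
\begin{enumerate}
\item The divisors of $\ba_{P,Q}$ and $\bd_{Q,P}$ have no common component.
\item The functions $\bd_Q$, $Q\in\cP(M)$, have no common zero.
\item On the unitary characters in a given component, $\bd_{P,Q}(\chi)^{-1}=\sum c_m\chi(m)$ with $\sum|c_m|<\infty$. The $v(m)$ are distinct and lie in the monoid generated by the weights of $Z$ on $\uu_{P,Q}$.
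\end{enumerate}
\end{Lem}

\begin{proof}
By \eqref{factors}, a component of the first divisor lies in a set $z^\lambda=c'$ with $|c'|\ge1$. A component of the second lies in a set $z^\mu=c$ with $|c|<1$. Here $\lambda$ and $\mu$ are weights on $\uu_{P,Q}$. If the components coincide, then $\mu$ is a positive multiple of $\lambda$, which contradicts these inequalities. This proves (1).

Given $z$, choose $Q$ with $|z^\lambda|\ge1$ for all weights $\lambda$ on $\uu_Q$. Then $\bd_Q(\chi_0z)\ne0$, which proves (2). For (3), expand each $(1-c_kz^{\lambda_k})^{-1}$ in a geometric series.
\end{proof}

\subsection{The Mellin transform}\label{mellin}
Let $I_P(\chi)$ be the space of locally constant functions on $G$ such that
\[
\varphi(gmu)=\chi(m)\delta_P(m)^{-1/2}\varphi(g)\qquad(m\in M,\ u\in U_P).
\]
A \emph{regular section} is a family $\varphi_\chi\in I_P(\chi)$, fixed by one open subgroup of $G$, whose values are regular functions of $\chi$. A rational family of operators is \emph{regular} if it preserves regular sections.

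The map $X_P\to G/P$ is a topologically trivial $M^\ab$-bundle over a compact base. Therefore
\[
f\longmapsto f_\chi=\int_{M^\ab}\chi(m)^{-1}(mf)\,dm
\]
is a $\cZ$-linear bijection from $\Cc(X_P)$ onto the regular sections.

Choose a Haar measure on the root subgroup of each reduced relative root. Give $U_P$ and $U_Q\cap U_{\bar P}$ the product measures. Give $X_P$ the invariant measure which equals $\delta_P(m)\,du\,dm$ on $U_{\bar P}\times M^\ab$. Then $L^2(X_P)$ is the direct integral, over unitary $\chi$, of the completions of $I_P(\chi)$ for the norm of $L^2(U_{\bar P})$.

We recall some standard facts \cite[IV.1, IV.3]{Wa}. The integral
\[
J_{P,Q}(\chi)\varphi(g)=\int_{U_Q\cap U_{\bar P}}\varphi(gu)\,du
\]
converges absolutely when $|\chi|$ is deep in a suitable cone. It extends to a rational family of intertwining operators $I_P(\chi)\to I_Q(\chi)$. For generic unitary $\chi$ its adjoint is $J_{Q,P}(\chi)$. Finally,
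\begin{equation}\label{mult}
J_{P,R}=J_{Q,R}J_{P,Q}\quad\text{if $Q$ is between $P$ and $R$.}
\end{equation}
In the domain of convergence, Fubini's theorem shows that $(\cR_{P,Q}f)_\chi$ converges absolutely and equals $J_{P,Q}(\chi)f_\chi$.

\section{The Borel case}\label{Sborel}

In this section $M=T$. We write $\xi$ for characters of $T$, and $A$ for the identity component of $(T^\vee)^{W_F}$. For $n\in N_G(T)$ with image $w\in W$, put $r(n)\varphi(g)=\varphi(gn)$. Then $r(n)$ maps $I_B(\xi)$ to $I_{wB}(w\xi)$. It commutes with the operators $J$ up to positive constants.

\subsection{Two known facts}\label{known}
We use the computation of Plancherel measures and local coefficients for the principal series (\cite[\S3]{KS}; see also \cite[Theorem 3.5 and Corollary 3.6]{Sh}). For split groups in any characteristic, it reduces to properties of the Fourier transform on $F^2$; cf.\ \cite[\S3]{GK}.

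The first fact is that the measures on the root subgroups can be chosen so that, for all Borel subgroups $B,B'$,
\begin{equation}\label{planch}
J_{B',B}(\xi)J_{B,B'}(\xi)=\gamma(0,\xi,\uu_{B',B},\psi)^{-1}\,\gamma(0,\xi,\uu_{B,B'},\bar\psi)^{-1}.
\end{equation}
We make this choice. Since $\uu_{B',B}$ is dual to $\uu_{B,B'}$, the right side does not change if $\psi$ and $\bar\psi$ are interchanged.

Now fix $B$. The Jacquet integral $\mathcal W_\xi$ is a Whittaker functional on $I_B(\xi)$, regular in $\xi$ and non-zero for every $\xi$ \cite{CS}. Let $n$ represent $w\in W$. The second fact is that there is a nowhere vanishing regular function $c_n$ such that
\begin{equation}\label{N}
N_w(\xi)=c_n(\xi)\,\frac{L(1,\xi,\uu_{B,w^{-1}B})}{L(0,\xi,\uu_{w^{-1}B,B})}\;r(n)J_{B,w^{-1}B}(\xi)
\end{equation}
satisfies $\mathcal W_{w\xi}\circ N_w(\xi)=\mathcal W_\xi$. It follows that
\begin{equation}\label{cocycle}
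N_{w'w}(\xi)=N_{w'}(w\xi)N_w(\xi).
\end{equation}
Indeed, the two sides are proportional by \eqref{mult} and \eqref{planch}, and both preserve $\mathcal W$.

The next lemma is also known. We include a short proof.

\begin{Lem}\label{rankone}
\begin{enumerate}
\item The family $L(0,\xi,\uu_{B',B})^{-1}J_{B,B'}(\xi)$ is regular.
\item Let $s$ be a simple reflection for $B$. If $L(0,\xi,\uu_{B,sB})=\infty$, then $s\xi=\xi$ and $N_s(\xi)=\id$.
\end{enumerate}
\end{Lem}

\begin{proof}
By \eqref{mult} we may assume $B'=sB$. Let $n$ represent $s$, and put $E=\uu_{B,B'}$. The ratio of $L(0,\xi,E)$ and $L(0,\xi,E^*)$ is a unit. Let $D\subset\widehat T$ be an irreducible divisor. Let $k$ and $l$ be the orders of the poles of $J_{B,B'}$ and of $L(0,\xi,E)$ along $D$.

Suppose $k>0$, and let $J^0$ be the leading coefficient of $J_{B,B'}$ at a generic $\xi\in D$. The orbit of the base point of $G/B$ under $U_{B'}\cap U_{\bar B}$ is compactified by the single point $nB$. If $\varphi\in I_B(\xi)$ vanishes at $n$, extend it to a regular section vanishing near $nB$. For this section $J_{B,B'}\varphi(1)$ is an integral over a compact set, so $J^0\varphi(1)=0$.

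By equivariance, $J^0$ is a non-zero multiple of $r(n)$. Hence $s\xi=\xi$ and $J^0$ is invertible. Conjugating by $r(n)$, we see that $J_{B',B}$ also has a pole of order $k$ along $D$ with invertible leading coefficient. So the left side of \eqref{planch} has a pole of order $2k$. The right side has a pole of order at most $2l$. Thus $k\le l$, which proves (1).

Suppose $l>0$. The weights of $A$ on $E$ are proportional. So for $\xi\in D$ all Frobenius eigenvalues on $E$ have absolute value $1$, and $L(1,\xi,E)$ is finite. By (1), $N_s$ is regular at each point of $D$. It is non-zero there because it preserves $\mathcal W$. Hence $k=l$.

By the above, $s$ fixes $D$ pointwise, and $N_s(\xi)$ is a multiple of the scalar operator $r(n^2)$ for $\xi\in D$. Since it preserves $\mathcal W_\xi$, it is the identity.
\end{proof}

\subsection{The pair $(H,V)$}\label{pair}
Fix $\xi_0\in\widehat T$ with parameter $\phi$. The representation $\Ad\circ\phi$ of $W_F$ is semisimple. Let $H$ be the identity component of the centralizer of $\phi$ in $G^\vee$, with Lie algebra $\hh$. Put
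\[
V=\{x\in\mathfrak g^\vee:\ \Ad\phi(\tau)x=|\tau|^{-1}x\ \text{ for all }\tau\in W_F\}.
\]
Then $H$ is reductive with maximal torus $A$, and $V$ is an $H$-module. The Weyl group $W_H$ is a subgroup of $W$, and $w(\xi_0z)=\xi_0\,w(z)$ for $w\in W_H$ and $z\in A$.

Let $\hh^+,V^+$ be the intersections of $\hh,V$ with $\uu_B$, and $\hh^-,V^-$ their intersections with $\uu_{\bar B}$. Then $V=V^+\oplus V^-$. The group $B_H=A\exp\hh^+$ is a Borel subgroup of $H$, and it preserves $V^+$.

Write $\xi_0$ as a unitary character times $z_0\in A$. Then $|z_0^\alpha|=1$ for the roots $\alpha$ of $H$, while $|z_0^\beta|=q$ for the weights $\beta$ of $V$. Hence
\begin{equation}\label{coprime}
\text{no weight of $V$ is zero or proportional to a root of $H$.}
\end{equation}

Let $\cO$ be the local ring of $A$ at $1$. We write $\sim$ for equality up to a unit of $\cO$. For $\lambda\ne0$ the element $1-z^\lambda$ is prime in $\cO$, and two such primes are associated only if the characters are proportional. For a representation $E$ of a torus put $\eu(E)=\det(1-z|E)$. If $E$ is a ${}^LT$-stable sum of root spaces in $\mathfrak g^\vee$, then
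\begin{equation}\label{Llocal}
L(0,\xi_0z,E)^{-1}\sim\eu(E\cap\hh),\qquad L(1,\xi_0z,E)^{-1}\sim\eu(E\cap V).
\end{equation}

Call a family $(y_w)_{w\in W_H}$ of elements of $\cO$ \emph{admissible} if
\begin{enumerate}
\item[(a)] $y_w\equiv y_{s_\alpha w}\pmod{1-z^\alpha}$ for all $w$ and all roots $\alpha$ of $H$;
\item[(b)] $y_w$ is divisible by $\eu\bigl(V^+/(V^+\cap wV^+)\bigr)$ for all $w$.
\end{enumerate}
The element in (b) equals $\eu(V^+\cap wV^-)$.

A \emph{local section} is a family $\varphi_z\in I_B(\xi_0z)$, fixed by one open subgroup of $G$, whose values lie in $\cO$. By the Iwasawa decomposition, it is an $\cO$-linear combination of regular sections. Put
\[
\ell_z(\varphi)=\bigl(J_{B,\bar B}(\xi_0z)\varphi\bigr)(1),\qquad \Delta=\eu(\hh^-),\qquad C=\eu(V^-).
\]
By Lemma~\ref{rankone}(1), the functional $\Delta(z)\ell_z$ is regular at $z=1$.

\begin{Prop}\label{tuple}
\begin{enumerate}
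\item For each local section $\varphi$ there is an admissible family with $y_1=\Delta(z)\ell_z(\varphi_z)$.
\item There is a local section $\varphi$ with $\ell_z(\varphi_z)=C(z)/\Delta(z)$.
\end{enumerate}
\end{Prop}

\begin{proof}
Write $\xi=\xi_0z$ and $N_w(z)=N_w(\xi)$. Let $D_\alpha$ be the identity component of the kernel of a root $\alpha$ of $H$. By \eqref{N}, Lemma~\ref{rankone}(1) and \eqref{Llocal}, the operator $\eu(V)N_{u'}(u\xi)$ is regular at $z=1$ for all $u,u'\in W$. By \eqref{coprime}, every $N_{u'}(u\xi)$ is therefore regular at a generic point of $D_\alpha$. We claim that
\begin{equation}\label{wall}
N_{s_\alpha}(z)=\id\quad\text{for generic }z\in D_\alpha .
\end{equation}
Choose $u\in W$ and a simple reflection $s$ such that $u\alpha$ is a weight of $\uu_{B,sB}$. Then $s_\alpha=u^{-1}su$. For $z\in D_\alpha$ the parameter of $\xi$ fixes the root space $\hh_\alpha$, so $L(0,u\xi,\uu_{B,sB})=\infty$. Lemma~\ref{rankone}(2) and \eqref{cocycle} give
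\[
N_{s_\alpha}(\xi)=N_{u^{-1}}(su\xi)N_s(u\xi)N_u(\xi)=N_{u^{-1}}(u\xi)N_u(\xi)=\id,
\]
as claimed.

Let us prove (1). For $w\in W_H$ define
\[
y_w(z)=\frac{C(w^{-1}z)}{C(z)}\,\Delta(w^{-1}z)\,\ell_{w^{-1}z}\bigl(N_{w^{-1}}(z)\varphi_z\bigr).
\]
Let $n\in N_G(T)$ represent $w^{-1}$. Up to a positive constant,
\[
J_{B,\bar B}\,r(n)\,J_{B,wB}=r(n)\,J_{wB,w\bar B}\,J_{B,wB}=r(n)\,J_{B,w\bar B}\,J_{wB,B}\,J_{B,wB}.
\]
Applying \eqref{planch}, \eqref{N} and \eqref{Llocal}, we obtain
\begin{equation}\label{ellN}
\ell_{w^{-1}z}\bigl(N_{w^{-1}}(z)\varphi_z\bigr)\sim
\frac{\eu(V^-\cap wV^+)}{\eu(\hh^+\cap w\hh^-)}\,(J_{B,w\bar B}\varphi_z)(n).
\end{equation}
Moreover
\[
\Delta(w^{-1}z)=\eu(w\hh^-),\qquad
\frac{C(w^{-1}z)}{C(z)}=\frac{\eu(V^+\cap wV^-)}{\eu(V^-\cap wV^+)}.
\]
Hence
\[
y_w\sim\eu(V^+\cap wV^-)\cdot\bigl[\eu(\hh^-\cap w\hh^-)\,(J_{B,w\bar B}\varphi_z)(n)\bigr].
\]
The bracket lies in $\cO$ by Lemma~\ref{rankone}(1). So $y_w\in\cO$ and (b) holds.

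For generic $z\in D_\alpha$ we have $(s_\alpha w)^{-1}z=w^{-1}z$. By \eqref{cocycle} and \eqref{wall} we also have $N_{w^{-1}s_\alpha}(z)=N_{w^{-1}}(z)$. Thus $y_w=y_{s_\alpha w}$ on $D_\alpha$, which is (a).

Let us prove (2). Take a local section $\varphi^0$ supported in $U_{\bar B}B$ whose restriction to $U_{\bar B}$ is a fixed compactly supported function of integral $1$. Then $\ell_z(\varphi_z^0)=1$. The integral in \eqref{ellN} is over a subset of $U_{\bar B}n$, which misses $U_{\bar B}B$ if $w\ne1$. So \eqref{ellN} vanishes for $\varphi^0$ when $w\neq1$. Consequently
\[
\varphi_z=C(z)\sum_{w\in W_H}\Delta(w^{-1}z)^{-1}N_w(w^{-1}z)\varphi^0_{w^{-1}z}
\]
satisfies $\ell_z(\varphi_z)=C/\Delta$.

It remains to see that $\varphi$ is regular at $1$. By Lemma~\ref{rankone}(1), the denominator of $N_w(w^{-1}z)$ divides $\eu(V^-\cap wV^+)$, and hence divides $C$. Also
\[
\Delta(z)/\Delta(w^{-1}z)=\operatorname{sgn}(w)\,z^{w\rho-\rho},
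\]
where $\rho$ is the half-sum of the positive roots of $H$. So $\Delta\varphi$ is regular at $1$. Its terms indexed by $w$ and $s_\alpha w$ cancel on $D_\alpha$, by \eqref{cocycle} and \eqref{wall}. Thus $\Delta\varphi$ is divisible by each of the distinct prime factors of $\Delta$, and $\varphi$ is regular.
\end{proof}

\section{A divisibility theorem}\label{Sdiv}

This section uses only a complex connected reductive group $H\supset B_H\supset A$, an $H$-module $V$ satisfying \eqref{coprime}, and a $B_H$-stable subspace $V^+$.

\begin{Thm}\label{div}
Let $e\in V^+$, and let $Z\subset A$ be a subtorus fixing $e$. Put $\mathfrak k=\{x\in\hh^-:xe\in V^+\}$. For every admissible family $(y_w)$, the restriction of $y_1$ to $Z$ is divisible by $\eu(\hh^-/\mathfrak k)$ in the local ring of $Z$ at $1$.
\end{Thm}

Let a torus act on a smooth variety $\cX$, and let $\cE$ be an equivariant coherent sheaf on $\cX$. For a fixed point $p$, let $[\cE]_p$ be the alternating sum of the characters of $\operatorname{Tor}_i^{\cO_{\cX,p}}(\cE_p,\CC)$. This is a regular function on the torus. Its formation commutes with restriction to subtori.

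\begin{Lem}\label{koszul}
\begin{enumerate}
\item The map $p\mapsto[\cE]_p$ is locally constant on the fixed locus.
\item Let $Y\ni p$ be an invariant closed subscheme, and suppose that $\cE$ is an $\cO_Y$-module. Then $[\cE]_p$ is divisible by $\eu(T_p\cX/T_pY)$. The quotient is a unit if $Y$ is smooth at $p$ and $\cE=\cO_Y$.
\end{enumerate}
\end{Lem}

\begin{proof}
Replace $\cX$ by an invariant affine neighbourhood of $p$. Then $\cE$ has a finite resolution by equivariant vector bundles. The characters of their fibres are locally constant on the fixed locus. This proves (1).

For (2), choose eigenfunctions $f_1,\dots,f_r$ in the ideal of $Y$ whose differentials form a basis of $N^*=(T_p\cX/T_pY)^*$. Complete them by eigenfunctions $g_1,\dots,g_d$ to a regular system of parameters at $p$, and compute $\operatorname{Tor}$ by the Koszul complex. Since the $f_i$ kill $\cE$, the result is
\[
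\Lambda^\bullet N^*\otimes H_\bullet(g_1,\dots,g_d;\cE_p).
\]
The first factor contributes $\eu(N^*)$, which is $\eu(N)$ up to a unit. If $Y$ is smooth at $p$ and $\cE=\cO_Y$, the second factor is $\CC$.
\end{proof}

\subsection{Proof of Theorem~\ref{div}}
Put $\cX=H/B_H\times V^+$. Let $Y\subset\cX$ be the zero scheme of the section
\[
(gB_H,x)\longmapsto x\bmod gV^+
\]
of the vector bundle with fibres $V/gV^+$. Over the Schubert cell of $w\in W_H$, the underlying set of $Y$ is a vector bundle whose fibre at $w$ is $V^+\cap wV^+$. Let $Y_w\subset Y$ be the closure of this bundle, with the reduced structure. Define
\[
y^{(w)}_u=[\cO_{Y_w}]_{(u,0)}\in\cO\qquad(u\in W_H).
\]

\emph{Step 1: each family $y^{(w)}$ is admissible.} The points $(u,0)$ and $(s_\alpha u,0)$ lie on a projective line fixed pointwise by the torus $D_\alpha=(\ker\alpha)^0$. So (a) follows from Lemma~\ref{koszul}(1). At $(u,0)$ we have $T\cX/TY=V^+/(V^+\cap uV^+)$. So (b) follows from Lemma~\ref{koszul}(2).

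\emph{Step 2: the families $y^{(w)}$ span all admissible families over $\cO$.} We have $y_u^{(w)}=0$ unless $u\le w$ in the Bruhat order. The variety $Y_w$ is smooth at $(w,0)$, so Lemma~\ref{koszul}(2) gives
\begin{equation}\label{diag}
y^{(w)}_w\sim\eu\bigl(V^+/(V^+\cap wV^+)\bigr)\prod_{\alpha>0,\ w^{-1}\alpha>0}(1-z^\alpha).
\end{equation}
Let $y\ne0$ be admissible, and choose $w$ of maximal length with $y_w\ne0$. For each $\alpha$ in the product, $s_\alpha w$ is longer than $w$. Hence $y_{s_\alpha w}=0$, and $1-z^\alpha$ divides $y_w$ by (a).

The first factor in \eqref{diag} divides $y_w$ by (b). The displayed factors are pairwise coprime by \eqref{coprime}. So $y_w^{(w)}$ divides $y_w$. Subtracting a multiple of $y^{(w)}$ removes $w$ from the support of $y$, and the only other entries that change have smaller length. We conclude by induction.

\emph{Step 3: the theorem holds for $y=y^{(w)}$.} The torus $Z$ fixes the line $\{1\}\times\CC e\subset Y$ pointwise. By Lemma~\ref{koszul}(1),
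\[
y_1^{(w)}|_Z=[\cO_{Y_w}]_{(1,e)}.
\]
The tangent space of $\cX$ at $(1,e)$ is $\hh^-\oplus V^+$. The differential of the section defining $Y$ is $(x,x')\mapsto-xe\bmod V^+$. Hence $T\cX/TY=\hh^-/\mathfrak k$ at this point, and Lemma~\ref{koszul}(2) gives the divisibility. Together with Step 2, this proves the theorem.\qed

\section{Proof of Theorems~\ref{existence} and~\ref{formula}}\label{Sproof}

We return to an arbitrary $M$. For $P\in\cP(M)$ put $B=B_MU_P$. The characters $\xi^\pm=\chi\delta_{B_M}^{\pm1/2}$ of $T$ have parameters $\tau\mapsto|\tau|^{\pm h/2}\phi_\chi(\tau)$. We have $\uu_{P,Q}=\bigoplus_jE_j\otimes\operatorname{Sym}^{2j}\CC^2$. So for either sign
\begin{equation}\label{strings}
\uu_{P,Q}\circ\phi_{\xi^\pm}\simeq\bigoplus_j\ \bigoplus_{i=-j}^{j}|\cdot|^i\otimes(E_j\circ\phi_\chi),
\end{equation}
where $i$ increases in steps of $1$. The same holds for $\uu_{Q,P}$ with $E_j^*$ in place of $E_j$.

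\subsection{Proof of Theorem~\ref{existence}}
First let $P,Q$ be adjacent, and put $B'=B_MU_Q$. Then $I_P(\chi)\subset I_B(\xi^+)$, and $J_{P,Q}(\chi)$ is the restriction of $J_{B,B'}(\xi^+)$. By \eqref{planch} and \eqref{strings},
\[
(J_{Q,P}J_{P,Q})^{-1}=\prod_j\prod_{i=-j}^j\gamma(i,\chi,E_j^*,\psi)\,\gamma(i,\chi,E_j,\bar\psi).
\]
We have $\gamma(i,\chi,E_j^*,\psi)\gamma(1-i,\chi,E_j,\bar\psi)=1$. So all factors cancel except those with $i=-j$.

One of $\uu_{P,Q}$ and $\uu_{Q,P}$ lies in $\uu_{P_0}$, and the other lies in $\uu_{\bar P_0}$. The remaining product is therefore $\gamma_{P,Q}\gamma_{Q,P}$. Thus $\gamma_{P,Q}J_{P,Q}$ and $\gamma_{Q,P}J_{Q,P}$ are mutually inverse. For generic unitary $\chi$ they are also adjoint, because $\overline{\gamma_{P,Q}(\chi)}=\gamma_{Q,P}(\chi)$. Hence they are unitary.

By \eqref{mult}, the operators $\gamma J$ are multiplicative along minimal galleries. So they are unitary for all $P,Q$, and we define $\cF_{P,Q}$ as their direct integral.

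It suffices to check transitivity when $Q$ and $R$ are adjacent. If $Q$ is between $P$ and $R$, it follows from \eqref{mult}. Otherwise $R$ is between $P$ and $Q$. Then $\cF_{P,Q}=\cF_{R,Q}\cF_{P,R}$, and we use $\cF_{R,Q}^{-1}=\cF_{Q,R}$.\qed

\begin{Prop}\label{poles}
Let $b$ be a rational function on $\widehat M^\ab$. The family $b\,J_{P,Q}$ is regular if and only if $b/\ba_{P,Q}$ is regular.
\end{Prop}

\begin{proof}
Assume first that $Q=\bar P$. Every regular section of $I_P$ has the form
\[
\Phi_{P,\chi}(g)=\int_M\int_{U_P}\Phi(gmu)\,\delta_P(m)^{1/2}\chi(m)^{-1}\,du\,dm
\]
with $\Phi$ locally constant and compactly supported on $G$. The same is true for $I_B$. Integration over the big cell of $M$ gives, for a suitable Haar measure on $M$,
\[
\int_{U_{\bar B}\cap M}\Phi_{B,\xi^-}(gu)\,du=\Phi_{P,\chi}(g).
\]
Integrating over $U_{\bar P}$, we get
\begin{equation}\label{restrict}
\bigl(J_{B,\bar B}(\xi^-)\Phi_{B,\xi^-}\bigr)(1)=\bigl(J_{P,\bar P}(\chi)\Phi_{P,\chi}\bigr)(1)
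\end{equation}
in the domain of convergence.

Fix any $\chi_0\in\widehat M^\ab$, and apply Section~\ref{pair} to $\xi_0=\chi_0\delta_{B_M}^{-1/2}$. Since $[h,e]=2e$, we have $e\in V^+$. The torus $Z\subset A$ fixes $e$.

On the negative root spaces of $\mathfrak m^\vee$, the Frobenius eigenvalues have absolute value less than $1$. Hence $\hh^-$ and $V^-$ lie in $\uu_{\bar P}$. In particular $\Delta|_Z\ne0$, so \eqref{restrict} is an identity of rational functions of $\chi=\chi_0z$, $z\in Z$.

Moreover $[\hh^-,e]\subset V\cap\uu_{\bar P}=V^-$. So the space $\mathfrak k$ of Theorem~\ref{div} is the kernel of $\operatorname{ad}e$ on $\hh^-$. In other words, $\mathfrak k$ is the space of $\phi_{\xi_0}$-invariants in the kernel of $\operatorname{ad}e$ on $\uu_{\bar P}$. The parameter $\phi_{\xi^-}$ acts on this kernel as $\bigoplus_j|\cdot|^{-j}\otimes(E_j^*\circ\phi_\chi)$. Therefore, in the local ring of $Z$ at $1$,
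\[
\eu(\mathfrak k)\sim\ba_{P,\bar P}(\chi_0z).
\]

By Proposition~\ref{tuple}(1), the left side of \eqref{restrict} equals $y_1/\Delta$ for an admissible family $y$. On $Z$ we have $\Delta=\eu(\mathfrak k)\eu(\hh^-/\mathfrak k)$. By Theorem~\ref{div}, the product of \eqref{restrict} with $\ba_{P,\bar P}$ is regular at $\chi_0$. Left translation of $\Phi$ gives the same at every point of $G$. Since $\chi_0$ is arbitrary, $\ba_{P,\bar P}J_{P,\bar P}$ is regular.

Conversely, suppose that $bJ_{P,\bar P}$ is regular. By \eqref{restrict} and Proposition~\ref{tuple}(2), the function $b\cdot(C/\Delta)|_Z$ is regular at $1$. By \eqref{Llocal} and \eqref{strings},
\[
\frac C\Delta\Big|_Z\sim\prod_j\prod_{i=-j}^j\frac{L(i,\chi,E_j^*)}{L(1+i,\chi,E_j^*)}
=\frac{\bd_{\bar P,P}(\chi)}{\ba_{P,\bar P}(\chi)}.
\]
So $b\,\bd_{\bar P,P}/\ba_{P,\bar P}$ is regular at every $\chi_0$. By Lemma~\ref{torus}(1), $b/\ba_{P,\bar P}$ is regular. This settles the case $Q=\bar P$.

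Now let $P,Q$ be adjacent. They lie in a parabolic $R$ with Levi factor $M_R$ such that $P\cap M_R$ and $Q\cap M_R$ are opposite. To compute $J_{P,Q}\varphi(g)$, apply the intertwining operator of $M_R$ to $m\mapsto\delta_R(m)^{1/2}\varphi(gm)$ and evaluate at $1$. The case just proved, applied to $M_R$, shows that $\ba_{P,Q}J_{P,Q}$ is regular. By \eqref{mult}, the same holds for all $P,Q$.

Finally, let $P,Q$ be arbitrary and suppose that $bJ_{P,Q}$ is regular. Then so is
\[
b\,\ba_{Q,\bar P}J_{P,\bar P}=(\ba_{Q,\bar P}J_{Q,\bar P})(bJ_{P,Q}).
\]
Hence $b\,\ba_{Q,\bar P}/\ba_{P,\bar P}=b/\ba_{P,Q}$ is regular.
\end{proof}

\subsection{Proof of Theorem~\ref{formula}}
Let $f\in\Cc(X_P)$. The function $b\cR_{P,Q}f$ is determined by its Mellin transform $bJ_{P,Q}f_\chi$ on a translate of the unitary characters in the domain of convergence. So it lies in $\Cc(X_Q)$ exactly when this rational section is regular. Now (1) follows from Proposition~\ref{poles}.

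Likewise, $b\cF_{P,Q}f$ is determined by the values of $b\gamma_{P,Q}J_{P,Q}f_\chi$ at almost all unitary $\chi$. These characters are Zariski dense. So $b\cF_{P,Q}$ maps $\Cc(X_P)$ to $\Cc(X_Q)$ exactly when $b\gamma_{P,Q}J_{P,Q}$ is regular. By Proposition~\ref{poles}, this means that $b\varepsilon_{P,Q}/\bd_{P,Q}$ is regular. This proves (2).

The functions $\bd_{P,Q}\cF_{P,Q}f$ and $g=\varepsilon_{P,Q}\cR_{P,Q}(\ba_{P,Q}f)$ lie in $\Cc(X_Q)$ and have the same Mellin transform. So they are equal. By Lemma~\ref{torus}(3), on each isotypic component we have $\cF_{P,Q}f=\sum c_m\,mg$, with convergence in $L^2$. The sum is locally finite because $M^\ab$ acts properly on $X_Q$. This proves (3).\qed

\section{The space $\cS(G,M)$}\label{Sspace}

\subsection{Proof of Theorem~\ref{schwartz}(1) and (2)}
We have $\bd_P=\bd_{\bar P,Q}\bd_{Q,P}$. By Theorem~\ref{formula}(2), $\bd_P\cF_{Q,P}\Cc(X_Q)\subset\Cc(X_P)$ for all $Q$. So the condition in (1) is necessary.

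For the converse we use the Nullstellensatz, as is done for spherical vectors in \cite[\S5]{BK02}. A smooth $f$ involves only finitely many components of $\widehat M^\ab$. By Lemma~\ref{torus}(2) there are $b_P\in\cZ$ with $\sum_Pb_P\bd_P=1$ on these components. If $f$ satisfies the condition, then $f=\sum_Pb_P\bd_Pf$ lies in $\sum_P\Cc(X_P)$. This proves (1).

Let $f\in\cS(X_P)$, and put $g=\bd_Pf\in\Cc(X_P)$. By Lemma~\ref{torus}(3), on each isotypic component $f=\sum c_m\,mg$ with $m^{-1}\in M_P^+$. The support of $mg$ is $(\operatorname{supp}g)m^{-1}$. This gives the first assertion of (2).

Over $\bar F$, every regular function on $\mathbf X_P$ is a sum of functions $p$ with $p(xm)=\omega(m)p(x)$, where $\omega$ is a dominant character of $\mathbf M^\ab$. We have $|\omega|\le1$ on $M_P^+$. So all regular functions are bounded on $\Omega M_P^+$, and this set is relatively compact in $\overline X_P$.\qed

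\subsection{Behaviour near the boundary}
Let $R\supset P$ be a parabolic subgroup with Levi factor $M_R$; we allow $R=G$. We pull functions on $X_R$ back to $X_Q$ for each $Q\in\cP(M)$ contained in $R$. The next statement says that, locally over $X_R$, the Schwartz space is built from the operators of $M_R$ alone.

\begin{Prop}\label{boundary}
The products $\kappa f$ with $\kappa\in\Cc(X_R)$ and $f\in\cS(X_P)$ span the space $\sum_{Q\subset R}\cF_{Q,P}\Cc(X_Q)$. In particular, they lie in $\cS(X_P)$.
\end{Prop}

\begin{proof}
Let $Q_1,Q_2\in\cP(M)$ be contained in $R$. The group $Z(M_R^\vee)$ acts trivially on $\uu_{Q_1,Q_2}$. So $\ba_{Q_1,Q_2}$, $\bd_{Q_1,Q_2}$ and $\varepsilon_{Q_1,Q_2}$ are unchanged when $\chi$ is twisted by a character of $M_R^\ab$. They therefore act through the kernel of $M^\ab\to M_R^\ab$, and commute with multiplication by $\kappa$.

The operator $\cR_{Q_1,Q_2}$ also commutes with $\kappa$, since it integrates along the fibres over $X_R$. By Theorem~\ref{formula}(3) and continuity, $\cF_{Q_1,Q_2}$ commutes with $\kappa$ on all of $L^2$.

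Given $g\in\Cc(X_Q)$ with $Q\subset R$, choose $\kappa$ equal to $1$ on the support of $g$. Then $\cF_{Q,P}g=\kappa\cF_{Q,P}g$. This proves one inclusion.

For the other, let $f\in\cS(X_P)$. For $Q\subset R$, let $Q'\subset R$ be the element of $\cP(M)$ such that $Q'\cap M_R$ is opposite to $Q\cap M_R$. Then $\bd_Q=\bd_{\bar Q,Q'}\bd_{Q',Q}$ and $\uu_{\bar Q,Q'}=\uu_{\bar R}$. Put $g=\bd_Q\cF_{P,Q}f$, which lies in $\Cc(X_Q)$ by Theorem~\ref{schwartz}(1). Then
\begin{equation}\label{cut}
\bd_{Q',Q}\,\cF_{P,Q}(\kappa f)=\kappa\cdot\bd_{\bar Q,Q'}^{-1}\,g .
\end{equation}

Expand $\bd_{\bar Q,Q'}^{-1}g=\sum c_m\,mg$ on each isotypic component. The $v(m)$ are distinct sums of weights of $\uu_{\bar R}$. The sum of the roots of $U_R$ is strictly negative on each such weight. Hence $\delta_R(m)\to\infty$, and the images of the elements $m$ leave every compact subset of $M_R^\ab$. Since $M_R^\ab$ acts properly on $X_R$, only finitely many terms survive multiplication by $\kappa$. Thus \eqref{cut} lies in $\Cc(X_Q)$.

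By Lemma~\ref{torus}(2) for the group $M_R$, the functions $\bd_{Q',Q}$ with $Q\subset R$ have no common zero. Choose $b_Q\in\cZ$ with $\sum_{Q\subset R}b_Q\bd_{Q',Q}=1$ on the finitely many components involved in $\kappa f$. Then
\[
\kappa f=\sum_{Q\subset R}\cF_{Q,P}\bigl(b_Q\,\bd_{Q',Q}\,\cF_{P,Q}(\kappa f)\bigr)
\]
lies in the required space.
\end{proof}

\subsection{Proof of Theorem~\ref{schwartz}(3)}
We may assume $P\ne G$. We use the standard description of the affine closure over $\bar F$ \cite{VP,Gro}. The ring $\bar F[\mathbf X_P]$ is graded by the dominant characters of $\mathbf M^\ab$, and the product of the pieces of degrees $\omega$ and $\omega'$ is the piece of degree $\omega+\omega'$. The $\mathbf G$-orbits in its spectrum are the varieties $\mathbf X_R$, where $\mathbf R$ runs over the parabolic subgroups over $\bar F$ that contain $\mathbf P$.

Let $R_1,\dots,R_k$ be the maximal proper parabolic $F$-subgroups containing $P$. The derived group is simply connected, so every dominant character of $\mathbf M^\ab$ is a sum of dominant characters of the $\mathbf M_{R_i}^\ab$. Hence the map $\overline X_P\to\prod_i\overline X_{R_i}$ is injective.

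Let $f\in\cS(X_P)$. By part (2), its support lies in a compact set $\Sigma\subset\overline X_P$. The pull-backs of locally constant functions on the $\overline X_{R_i}$ separate the points of $\Sigma$. So they generate the algebra of locally constant functions on $\Sigma$. It therefore suffices to show that $\kappa f\in\cS(X_P)$ when $\kappa$ is a locally constant function on one $\overline X_{R_i}$.

The only Galois-stable orbits in the affine closure of $\mathbf X_{R_i}$ are the open one and the closed one. The closed one projects isomorphically onto $\mathbf X_G=\mathbf G^\ab$. So $\kappa=\kappa_0+\kappa_1$, where $\kappa_0$ is pulled back from $X_G$ and $\kappa_1$ vanishes on a neighbourhood of $\overline X_{R_i}\setminus X_{R_i}$. On $\Sigma$ these two functions agree with elements of $\Cc(X_G)$ and $\Cc(X_{R_i})$ respectively. Proposition~\ref{boundary}, applied to $R=G$ and to $R=R_i$, gives $\kappa f\in\cS(X_P)$.\qed

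\end{document}
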